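\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\scB}{\mathcal{B}}
\newcommand{\scC}{\mathcal{C}}
\newcommand{\scP}{\mathcal{P}}
\newcommand{\scW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\Aut}{\operatorname{Aut}}
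\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\title[Hypertrees at all odd primes]{$G$-multiplicities and the global Cohen-Lenstra law for determinantal hypertrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the odd part of the first homology group of a random $2$-dimensional determinantal hypertree on $n$ vertices is cyclic with limiting probability $0.9775\ldots$. This is the value that Cohen and Lenstra predict for class groups of imaginary quadratic fields. More generally, all invariant factors of the odd part except the largest converge jointly in law.

Earlier limit theorems for this model concern fixed primes, and the known bound on the number of generators was $o(n^2)$. Our argument controls all odd primes at once. It treats the triangles as a list in a lattice, varies the coefficient group, and enlarges the list by long closed walks.
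\end{abstract}

\keywords{Determinantal hypertree, Cohen-Lenstra heuristics, $G$-Tutte polynomial, torsion}
\maketitle
\tableofcontents

\section{Introduction}

Hypertrees are the higher-dimensional analogues of spanning trees. A $2$-dimensional hypertree is a $\Q$-acyclic $2$-complex with complete $1$-skeleton. Its first homology is a finite group, which can be very large. Kalai's enumeration \cite{kalai} suggests weighting a hypertree by the square of the order of this group, and the resulting probability measure is determinantal (\cite{lyons}). Let $T$ be a random hypertree on $n$ vertices with this law.

Following the experiments in \cite{klnp}, Kahle and Newman \cite{kn} conjectured that for each fixed prime $p$, the $p$-part of $H_1(T;\Z)$ has the Cohen-Lenstra distribution in the limit. M\'esz\'aros \cite{mes-two} disproved this for $p=2$. For odd $p$ the conjecture is proved in the recent preprint \cite{local}.

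The heuristics also make global predictions, which involve all primes simultaneously. The best known one says that the odd part of an imaginary quadratic class group is cyclic with probability $0.9775\ldots$ (\cite{cl}). Such statements do not follow from limit laws at fixed primes. Nguyen and Wood \cite{nw} proved them for cokernels of $N\times N$ matrices with independent entries, under a hypothesis that forces at least $N^{\eps}$ nonzero entries in a typical row. A hypertree gives a matrix with three nonzero entries per row. Its homology has order $\exp(\Theta(n^2))$, so exponentially many primes must be considered. To our knowledge, the best bound valid for all primes is that $H_1(T;\Z)$ has $o(n^2)$ generators with high probability (\cite[Corollary 3]{mes-dense}).

This paper settles the global problem for the odd part. We prove that
\begin{equation*}
\lim_{n\to\infty}\PP\bigl(H_1(T;\Z)_{\odd}\text{ is cyclic}\bigr)
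=\prod_{p\text{ odd}}\Bigl(1+\frac{p}{(p-1)^2}\Bigr)\prod_{j\geq1}(1-p^{-j})=0.9775\ldots,
\end{equation*}
and we determine the limit law of all invariant factors but the largest (Theorem \ref{thm:main}). In particular, the number of generators of the odd part is bounded in probability.

We use the language of the $G$-Tutte polynomial of Liu, Tran and Yoshinaga \cite{lty}: a list in a finitely generated abelian group is studied through the homomorphisms from its quotients to a varying group $G$. For the list of triangles, $G=S^1\times S^1$ gives Kalai's weights, $G=\F_p$ detects the number of generators, and $G=S^1$ sees all primes together. Nothing forces the list to consist of triangles. We show that a few triangles of $T$ can be traded for closed walks of length about $\log n$, almost without changing the law of the quotient group. A long walk is much less likely than a triangle to lie in a given subspace, and this permits a union bound over the relevant primes.

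Several ideas are borrowed. Replacing some rows of a matrix by more concentrated ones goes back to Kahn, Koml\'os and Szemer\'edi \cite{kks}; see \cite{tv-det, maples}. Watching only the primes that divide a determinant is from \cite{nw}. The use of Hadamard's inequality together with an entropy estimate is due to M\'esz\'aros \cite{mes-dense}. Further credits are given where they apply.

The sections are arranged as follows.

In \S\ref{sec:back} we fix notation and collect the determinantal identities.

In \S\ref{sec:small} we exclude cycles and cocycles of small support, uniformly in the prime.

In \S\ref{sec:zeros} we show that a cocycle with many zeros takes few values. We then describe the quotient by all but a few triangles of $T$.

In \S\ref{sec:walks} we introduce the list of closed walks, couple it with $T$, and compare the concentration of long and short walks.

In \S\ref{sec:global} we treat large primes and then small primes, and deduce the main theorem.

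\medskip
\noindent\emph{Conventions}: Throughout, $n$ is sufficiently large. The letters $c, C$ denote positive constants that may change from line to line. We identify $\F_p$ with a subgroup of $S^1=\R/\Z$ and write $e(x)=\exp(2\pi\sqrt{-1}x)$. A homomorphism \emph{kills} an element if it vanishes on it.

\section{Background}
\label{sec:back}

This section recalls $G$-multiplicities, determinantal hypertrees and the moment method.

\subsection{$G$-multiplicities}

For a list $\scB$ in a finitely generated abelian group $\Gamma$, put $H(\scB)=\Gamma/\langle\scB\rangle$. The \emph{$G$-multiplicity} of \cite{lty} is
\[
m(\scB;G)=\#\Hom(H(\scB)_{\tor},G).
\]
Thus $m(\scB;S^1)=\#H(\scB)_{\tor}$. If $\Gamma$ is free, then $m(\scB;\F_p)=p^j$, where $j$ is the amount by which the rank of $\scB$ drops modulo $p$.

\begin{lemma}
\label{lem:primes}
Let $\scB$ and $\scC$ be finite lists of vectors of length at most $n$ in $\Z^s$, where $s\leq n^2$. Then $m(\scB;S^1)$ has at most $n^3$ prime divisors. For all but at most $(\#\scC+1)n^3$ primes $p$, the list $\scB$ has the same rank, and spans the same elements of $\scC$, over $\F_p$ as over $\Q$.
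\end{lemma}
\begin{proof}
The number $m(\scB;S^1)$ divides a nonzero minor, so it is at most $n^{n^2}$. Exclude the primes that divide $m(\scB;S^1)$ or $m(\scB\cup\{\alpha\};S^1)$ for some $\alpha\in\scC$.
\end{proof}

From now on $\Gamma$ is the lattice of $1$-cycles of the complete graph on $[n]$. It is a direct summand of rank $r=\binom{n-1}2$ in the lattice of $1$-chains, which has rank $N=\binom n2$. Let $\A$ be the list of the boundaries $\partial\tau$ of all triangles. We identify a triangle with its boundary. For $S\subset\A$, the group $H(S)$ is the first homology of the corresponding complex.

Each $\psi\in\Hom(\Gamma,G)$ is represented by a cochain $f:[n]^2\to G$, with $f(i,i)=0$ and $f(j,i)=-f(i,j)$. It is unique up to adding a coboundary $g(j)-g(i)$. We write $f(ijl)=f(i,j)+f(j,l)+f(l,i)$. For a vertex $v$, the cochain $(i,j)\mapsto f(vij)$ also represents $\psi$.

For $G=S^1$, define the Hermitian matrix $X_\psi=(e(f(i,j)))_{i,j}$ and put
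\[
a(\psi)=\|X_\psi\|/n,
\]
where $\|\cdot\|$ is the operator norm. The eigenvalues of $X_\psi/n$ do not depend on $f$, and their squares sum to $1$.

\subsection{Determinantal hypertrees}

A hypertree is a sublist $T\subset\A$ of size $r$ with $H(T)$ finite. We choose $T$ with probability proportional to $m(T;S^1\times S^1)=(\#H(T))^2$. Put $d_p=\dim H(T)\otimes\F_p$. Let $T_k$ be obtained from $T$ by deleting $k$ uniformly random triangles.

Let $\Pi$ be the orthogonal projection of $\R^N$ onto $\Gamma_\R^\perp$, the space of coboundaries. Its diagonal entries are $2/n$. For weights $w_\tau\geq0$ put
\[
A_w=\frac1n\sum_\tau w_\tau\,\partial\tau\,\partial\tau^{\mathsf T}.
\]
We write $A_Y$ if $w$ is the indicator of $Y\subset\A$. Then $A_\A=I-\Pi$. Since $\#H(T)$ is proportional to the determinant of $T$ in $\Gamma_\R$, the Cauchy-Binet formula gives
\begin{align}
\E\prod_{\tau\in T}w_\tau&=\det(A_w+\Pi),\label{eq:cb}\\
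\PP(T\smallsetminus S\subset Y\mid T_k=S)&=\det(A_Y|\,S^\perp\cap\Gamma_\R).\label{eq:cond}
\end{align}
In \eqref{eq:cond} we restrict the quadratic form $A_Y$. Likewise $\PP(R\subset T)$ is the Gram determinant of $R$ divided by $n^{\#R}$. Hence for disjoint $R$ and $R'$,
\begin{equation}
\label{eq:incl}
\PP(R\cup R'\subset T)\leq\PP(R\subset T)\,(3/n)^{\#R'}.
\end{equation}

Let $U$ be a set of edges of maximum degree at most $\eps n$, where $\eps<1/2$, and let $U'$ be its complement. The principal submatrix $\Pi_{UU}$ has norm at most $2\eps$. Put $A=A_Y$ and $M=A_Y+\Pi$. Replacing the basis vectors $1_e$, $e\in U$, by $(I-\Pi)1_e$ gives
\begin{equation}
\label{eq:block}
\PP(T\subset Y)=\det(I-\Pi_{UU})^{-2}
\det\begin{pmatrix}A_{UU}&A_{UU'}\\A_{U'U}&M_{U'U'}\end{pmatrix}.
\end{equation}

We use one concentration inequality, \cite[Theorem 3.2]{pp}. Let $F$ be a $1$-Lipschitz function of a determinantal point set with Hermitian kernel and expected size $\nu$. Then
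\begin{equation}
\label{eq:pp}
\PP(|F-\E F|>t)\leq5\exp\bigl(-t^2/(16(t+2\nu))\bigr).
\end{equation}

\subsection{The Cohen-Lenstra distribution}

Let $Y_p$ be independent random abelian $p$-groups with
$\PP(Y_p\simeq B)=\prod_{j\geq1}(1-p^{-j})/\#\Aut B$. By \cite{cl}, $Y_p$ has rank $d$ with probability
\[
\pi_p(d)=p^{-d^2}\prod_{j\geq1}(1-p^{-j})\prod_{j=1}^d(1-p^{-j})^{-2}.
\]

\begin{theorem}[{\cite[\S3]{wood}}]
\label{thm:wood}
Let $b$ be a positive integer and let $H_n$ be random finitely generated abelian groups. Suppose that $\E\,\#\Sur(H_n,G)\to1$ for each finite abelian group $G$ with $bG=0$. Then $H_n\otimes\Z/b\Z$ converges in law to $\bigoplus_{p\mid b}Y_p\otimes\Z/b\Z$.
\end{theorem}

\section{Small cycles and sparse homomorphisms}
\label{sec:small}

In this section, we show that cycles and cocycles of $T$ have large support. The exceptional events do not depend on the prime.

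\subsection{Cores}

A \emph{core} is a nonempty set of triangles in which no edge is covered exactly once. The support of a nonzero $2$-cycle over any field is a core. The next lemma adapts the corresponding result of \cite{allm} for independent triangles.

\begin{lemma}
\label{lem:core}
There is $\delta_0>0$ with the following property. Let $T^+$ consist of $T$ and at most $n$ further independent uniform triangles. With probability $1-O(1/n)$, every core in $T^+$ has more than $\delta_0n^2$ triangles.
\end{lemma}
\begin{proof}
A given set of $m$ triangles lies in $T^+$ with probability at most $(4/n)^m$. It suffices to consider cores that are connected through edges.

The boundary of a tetrahedron must use an added triangle, so it occurs with probability $O(1/n)$. Any other connected core has at most $m-1$ vertices, because each vertex lies in at least three triangles. This settles $m<100$.

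Put $\gamma=(m/n^2)^{1/4}$. A core has at most $3m/2$ edges. Call a vertex heavy if its degree exceeds $\gamma n$, and light otherwise. There are $h\leq3\gamma^3n$ heavy vertices, and they can be chosen in at most $2^m$ ways.

Starting from some initial triangles, process the discovered edges in turn. At each edge, list the new triangles on it by their third vertices. The numbers of triangles listed at the successive edges can be chosen in $C^m$ ways.

Suppose that at least $m/2$ triangles have two or more heavy vertices. Take $\lceil m/2\rceil$ of them as initial triangles. These can be chosen in at most $(C\gamma^2n)^{\lceil m/2\rceil}$ ways, so there are at most $(C\gamma n)^m$ such cores.

Otherwise start from one triangle. Call a listed triangle cheap if its third vertex is heavy, or is joined by a discovered edge to a light end of the processed edge. There are at most $5\gamma n$ such vertices. Let $t_i$ be the number of triangles with $i$ heavy vertices, and let $t_i'$ be the number of cheap ones among them. For $i=0,1$, each of the other $t_i-t_i'$ triangles discovers at least $2-i$ edges with two light ends. Hence
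\[
2(t_0-t_0')+(t_1-t_1')\leq(3t_0+t_1)/2.
\]
Since $t_0+t_1>m/2$, this gives $t_0'+t_1'\geq m/8$. So there are at most $n^2(C\gamma^{1/8}n)^m$ such cores.

Finally, $\sum_{100\leq m\leq\delta_0n^2}n^2\bigl(C(m/n^2)^{1/32}\bigr)^m=O(1/n)$ if $\delta_0$ is small.
\end{proof}

\subsection{Sparse homomorphisms}

For a fixed prime, cocycles of small support are analyzed in \cite{mes-small, local}, where the special role of unicyclic supports appears. We need a version that does not count the values of the cocycle.

\begin{proposition}
\label{prop:sparse}
There is $\delta_1\in(0,1/4)$ such that the following holds with probability $1-O(1/n)$. For every odd prime $p$, every nonzero $\psi\in\Hom(H(T),\F_p)$ is nonzero on more than a fraction $2\delta_1$ of all triangles.
\end{proposition}
\begin{proof}
Fix a small $\eps>0$, put $\gamma=\eps/256$, and take $\delta_1$ small in terms of $\eps$. Suppose that $\psi$ is a counterexample. Let $f$ be a representative with the fewest nonzero edges, so that it has at most $\delta_1n^2$ of them.

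Call a vertex heavy if it meets more than $\eps n$ nonzero edges. There are $h\leq2\delta_1n/\eps$ heavy vertices. Let $L$ be the set of the other vertices, let $U$ be the set of nonzero edges inside $L$, and put $k=\#U$.

\emph{Step 1: forbidden triangles.}
Let $i$ be heavy. By minimality, $0$ is a most frequent value of $f(i,\cdot)$. Partition $L$ by the values of $f(i,\cdot)$. If the largest class has at least $\#L/3$ elements, let $L_i$ be its complement in $L$. Otherwise let $L_i$ be a union of classes of total size between $\#L/3$ and $2\#L/3$. In both cases $\eps n/2\leq\#L_i\leq2\#L/3$.

Now $T\subset Y$, where $Y$ is the complement of the following set of triangles:
\begin{itemize}
\item triangles inside $L$ with exactly one edge in $U$;
\item $ijl$ with $i$ heavy, $j\in L_i$, $l\in L\smallsetminus L_i$ and $jl\notin U$;
\item $ijl$ with $i$ heavy, $\#L_i<\#L/3$, $j,l\in L\smallsetminus L_i$ and $jl\in U$.
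\end{itemize}
We bound the sum of $\PP(T\subset Y)$ over $L$, $(L_i)$ and $U$. Put
\[
Q=\sum_i\#L_i\,(\#L-\#L_i)\geq h\eps n^2/8.
\]
The triangles of $Y$ with exactly one edge in $U$ belong to a set of at most $3Q$ triangles that does not depend on $U$. Each has exactly one heavy vertex. We call them \emph{sources}.

Apply the inequalities of Fischer and Hadamard to \eqref{eq:block}. The entry $M_{ee}$ equals $1$ minus $1/n$ times the number of forbidden triangles on $e$. Summed over the edges $e\notin U$ inside $L$, these numbers are at least $Q-kh+2k(n-h-2\eps n)$.

For $i$ heavy and $j\in L$, let $ns_{ij}$ be the size of that one of $L_i$, $L\smallsetminus L_i$ which contains $j$. For $e=ij$ we have
\[
M_{ee}\leq s_{ij}+\frac{h+\deg_Uj}n\leq(s_{ij}+\gamma)\exp\Bigl(\frac{h+\deg_Uj}{\gamma n}\Bigr).
\]
Therefore, with $x=e^{-2+C\eps}$,
\begin{equation}
\label{eq:sparse}
\PP(T\subset Y)\leq x^k\det(A_{UU})\;e^{-Q/n+h^2/\gamma}\prod_{i,j}(s_{ij}+\gamma).
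\end{equation}

\emph{Step 2: pieces.}
By Cauchy-Binet, $\det A_{UU}=n^{-k}\sum_R\det(R,U)^2$. Here $R$ runs over the $k$-subsets of $Y$, and $(R,U)$ is the signed incidence matrix. We call the triangles of $R$ rows. A nonsingular pair $(R,U)$ splits into connected nonsingular square blocks, which we call \emph{pieces}. Give a piece with $k$ edges the weight $(x/n)^k\det^2$. Then $\sum_Ux^k\det A_{UU}$ is at most the exponential of the total weight of all pieces.

Explore a piece from one edge. Process the discovered edges in turn, and list the new rows on each. A listed row is \emph{ordinary} if it has two entries and discovers one edge. It is \emph{double} if it discovers two edges, and \emph{tight} otherwise. At a given edge there are at most $2n$ possible ordinary rows and $n$ possible double rows. There are at most $12\eps n$ possible tight rows, since the third vertex is heavy or is joined to the edge by a discovered edge.

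The ordinary rows form a forest on the edges. Eliminating them shows that $|\det|$ is at most the product of the numbers of entries of the other rows. So we may give weight $1/n$ to each ordinary row and $9/n$ to each other listed row. A piece is square, so it has at least as many tight rows as double rows. We may thus multiply these two kinds of weights by $\eps^{-1/2}$ and $\eps^{1/2}$, respectively. Finally, we give each processed edge the weight $1.1x$ in place of $x$.

We claim that, when $j$ discovered edges remain to be processed, all possible completions have total weight at most $4^{-j}$. This follows by induction on the number of remaining steps. Indeed, if each newly discovered edge is charged $1/4$, then processing one edge contributes at most
\begin{equation}
\label{eq:branch}
1.1\,x\exp\bigl(2/4+C\sqrt\eps\bigr)\leq1/4.
\end{equation}
The inequality holds for small $\eps$ because $1.1e^{-3/2}<1/4$.

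Explore a piece that contains a source from the edge of that source, with the source itself already listed at weight $1/n$. The claim shows that such pieces have total weight at most $3Q/(4n)$.

Now take a piece without sources, with $k$ edges and $v$ vertices. Call a row \emph{stale} if its third vertex had been seen before. There are $k-v+2$ stale rows. At a given edge there are at most $8k$ possible stale rows. So \eqref{eq:branch} remains true if their weights are multiplied by $\max(1,\eps n/k)$. Hence the pieces with $k$ edges and at least $j$ stale rows have total weight at most
\begin{equation}
\label{eq:stale}
n^2\,1.1^{-k}\,(k/\eps n)^j.
\end{equation}

The edges of a piece without sources do not form a tree. For on a bipartite graph, the cochain equal to $1$ from one side to the other kills every row with two entries. Thus $k\geq v$. By \eqref{eq:stale}, pieces without sources have total weight $O(1)$, and those with $k>v$ have total weight $O(1/n)$. By \eqref{eq:stale} and symmetry, pairs of such pieces with a common vertex also have total weight $O(1/n)$.

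\emph{Step 3: summation.}
For each heavy $i$, grouping the sets $L_i$ by size gives
$\sum_{L_i}\prod_j(s_{ij}+\gamma)\leq(n+1)(1+2\gamma)^n$. By \eqref{eq:sparse}, the cases $h\geq1$ contribute at most
\[
C\sum_{h\geq1}\bigl(n(n+1)e^{2\gamma n+h/\gamma-\eps n/32}\bigr)^h\leq e^{-cn},
\]
where the sum is over $h\leq2\delta_1n/\eps$. For $h=0$, the graphs $U$ having a component with more edges than vertices contribute $O(1/n)$.

It remains to exclude the case where $h=0$ and each component of $U$ has at most one cycle. Restricting $f$ to a component, we may assume that $U$ is connected. We construct a nonzero rational cochain supported in $U$ that kills $T$. It is not a coboundary, since the complement of $U$ is connected, so it contradicts the finiteness of $H(T)$.

Lift the values of $f$ to integers in $(-p/2,p/2)$. A triangle of $T$ with two edges in $U$ imposes a relation $f(u,v)=f(u,w)$, and the lift satisfies it because $p$ is odd. We are done unless the cycle of $U$ is a triangle $uvw\in T$.

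In that case, link two edges of $U$ if they occur in such a relation. If there are two or more linked classes, we rescale the lift on each class so that it also kills $uvw$. If there is only one, take a shortest chain of links between two sides of $uvw$, say $uv$ and $vw$. It stays in the tree formed by these two sides and the branches at $v$, so $f(v,u)=f(v,w)$. Then $f(uvw)=f(w,u)\neq0$, which is impossible.
\end{proof}

\begin{definition}
A homomorphism on $\Gamma$ is \emph{sparse} if it is nonzero on at most a fraction $\delta_1$ of all triangles.
\end{definition}

\section{Homomorphisms with many zeros}
\label{sec:zeros}

In this section, we obtain a first bound on the ranks $d_p$ and describe the group $H(T_D)$.

\subsection{Many zeros force few values}

\begin{proposition}
\label{prop:zeros}
For all $\eta,\delta>0$ there is a constant $M$ such that the following holds with probability $1-e^{-cn^2}$. Let $G$ be a vector space over any prime field $\F_p$. Let $f$ be a $G$-valued cochain that kills all but at most $n$ triangles of $T$ and vanishes on at least $\eta n^2$ edges. Then some set of $M$ elements of $G$ contains $f(ijl)$ for all but $\delta n^3$ triples $(i,j,l)$.
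\end{proposition}
\begin{proof}
We choose $\beta$ small in terms of $\eta$ and $\delta$, then $z$ small in terms of $\beta$, and an integer $J\geq12/z^3$.

\emph{Step 1: labels.}
For $e=ij$, let $u_e$ be the fraction of vertices $l$ with $f(ijl)=0$. We have $\sum_{s\geq1}2^su\,e^{-2^su}\leq3$ for all $u\geq0$. So there is $m\in\{2,4,\dots,2^J\}$ with $\sum_emu_ee^{-mu_e}\leq3N/J$.

Choose random vertices $v_1,\dots,v_m$. Put $g_s=f(v_s,\cdot)$ and $g_0=0$. Label the edge $ij$ by the least $s$ with $f(i,j)=g_s(j)-g_s(i)$, or by $*$ if there is none. An edge gets $*$ with probability at most $e^{-mu_e}$. We may therefore fix the vertices so that
\begin{equation}
\label{eq:star}
\text{at most $2n^3/(Jm)$ triangles killed by $f$ contain a $*$-edge.}
\end{equation}
Denote the labelling by $x$. Let $K$ be the graph of edges not labelled $*$, and also its adjacency matrix.

For distinct $i,j,l$, define the \emph{product} of a label $s$ on $il$ and a label $s'$ on $lj$ as the least $s''$ with
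\[
g_s(l)-g_s(i)+g_{s'}(j)-g_{s'}(l)=g_{s''}(j)-g_{s''}(i).
\]
The product is $*$ if there is no such $s''$, if $s$ or $s'$ is $*$, or if $l\in\{i,j\}$.

This multiplication rule is determined by which of $O(n^3)$ integral linear forms in the $(m+1)n$ variables $g_s(i)$ vanish. The vanishing forms are exactly those spanned over $\F_p$ by some $(m+1)n$ or fewer of them. By Lemma \ref{lem:primes}, only $\exp(O(n\log n))$ rules arise from all $p$ and $G$ together.

Let $q_e$ be the distribution of the product of $x(il)$ and $x(lj)$, for $e=ij$ and uniform $l$. Let $P$ be the matrix with entries $1-q_{ij}(*)$ and zero diagonal. We claim that with probability $1-e^{-cn^2}$, every $f$ as above satisfies
\begin{equation}
\label{eq:KP}
\|K-P\|\leq2\beta n.
\end{equation}

\emph{Step 2: a fixed rule and labelling.}
Let $S\subset T$ consist of the triangles killed by $f$. Let $S_0$ consist of those among them that lie inside $K$.

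Regard triangles as linear forms over $\F_p$ in the $N+(m+1)n$ variables $f(e)$ and $g_s(i)$. The $\#K$ forms $f(i,j)-g_{x(ij)}(j)+g_{x(ij)}(i)$, $ij\in K$, are independent. Extend them by elements of $S\smallsetminus S_0$ to a basis of the span of both families. Let $R$ be the set of unused elements of $S\smallsetminus S_0$, and put $b=\#R$ and $S_1=S\smallsetminus R$. Counting dimensions gives
\[
\#S_0\geq\#K-b-(m+3)n.
\]

The set $R$ is contained in the set of triangles that have a $*$-edge and are spanned by $S_1$ and the $\#K$ forms. By \eqref{eq:star}, this set has at most $2n^3/(Jm)$ elements. Given $x$ and $S_1$, it has only $n^{O(1)}$ possible values, by Lemma \ref{lem:primes}. By \eqref{eq:incl}, the sum over $R$ therefore costs a factor of at most $n^{O(1)}(6n^2/Jm)^b/b!$.

Put $t=(m+1)/z$ and define weights as follows. Let $w_\tau=t$ if $\tau$ lies inside $K$ and each of its labels is the product of the other two. Let $w_\tau=1$ if $\tau$ has a $*$-edge and, at each of its $*$-edges, the product of the other two labels is $*$. Otherwise let $w_\tau=0$.

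All triangles of $S_1$ have positive weight, those of $S_0$ have weight $t$, and $\#(T\smallsetminus S_1)\leq n+b$. Expanding the product below, we get
\[
\sum_{S_1}\PP(S_1\subset T)\leq t^{-\#K+b+(m+3)n}z^{-n-b}\,\E\prod_{\tau\in T}(w_\tau+z).
\]
The diagonal entry of $A_w$ at $e$ is at most $tq_e(x(e))+1$ for $e\in K$, and at most $q_e(*)$ otherwise. Apply \eqref{eq:cb} and Hadamard's inequality, and sum over $b$. Since $6t/(zJm)\leq z$, the probability that the given rule and labelling occur is at most
\begin{equation}
\label{eq:label}
e^{O(n)+zn^2}\prod_e\bigl(q_e(x(e))+\zeta(x(e))\bigr),
\end{equation}
where $\zeta(*)=2z$ and $\zeta(s)=2z/(m+1)$ for $0\leq s\leq m$.

\emph{Step 3: summing over labellings.}
For each $x$, there is a sample of boundedly many vertices $l$ whose empirical distributions $\hat q_e$ satisfy
\[
\sum_{e}\sum_s|q_e(s)-\hat q_e(s)|\leq2z^2N/(m+1).
\]
Indeed, a random sample of size $m'$ gives at most $(m+2)N/\sqrt{m'}$ on average. Define probability distributions $\lambda_e=(\hat q_e+\zeta)/(1+4z)$. The product in \eqref{eq:label} is at most $e^{5zN}\prod_e\lambda_e(x(e))$.

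Given the rule, the family $(\lambda_e)$ depends only on the sample and on the labels of the edges meeting it. So it has $e^{O(n)}$ possible values. Let $P'$ be the matrix with entries $1-\lambda_{ij}(*)$ and zero diagonal. Its Frobenius distance from $P$ is at most $n\sqrt{7z}\leq\beta n$. Hence failure of \eqref{eq:KP} implies $\|K-P'\|>\beta n$.

If the labels are drawn independently from the $\lambda_e$, then $\E K=P'$. By Hoeffding's inequality and a net of the unit sphere, $\|K-P'\|>\beta n$ then has probability at most $e^{-c\beta^2n^2}$, with $c$ absolute. For $z$ small this outweighs all the other factors, and \eqref{eq:KP} follows.

\emph{Step 4: conclusion.}
Put $\kappa=\|K\|/n$. Since $K$ contains the zeros of $f$, we have $\kappa\geq2\eta$. Entrywise, $0\leq P\leq K^2/n$. So \eqref{eq:KP} gives $\kappa\leq\kappa^2+2\beta$, whence $\kappa\geq1-\beta/\eta$. The entries of $K$ sum to at least $\kappa^2n^2$. Thus those of $P$ sum to at least $(1-4\beta/\eta)n^2$.

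Consequently, for all but $4\beta n^3/\eta$ triples, $f(ilj)$ lies in a list of $m+1$ values that depends only on $(i,j)$. By cyclic symmetry, for all but $12\beta n^3/\eta$ triples this holds for each of the three pairs.

Let $n_g$ be the number of the remaining triples with value $g\in G$. The Loomis-Whitney inequality bounds $n_g^{2/3}$ by the largest of the three coordinate projections of this set of triples. Hence $\sum_gn_g^{2/3}\leq3(m+1)n^2$. The values with $n_g\leq(\beta n/(m+1))^3$ account for at most $3\beta n^3$ triples, and the number of other values is bounded.
\end{proof}

\subsection{A first bound on the ranks}

\begin{lemma}
\label{lem:rank}
There are a constant $k_0$ and an event $\Omega$ of probability $1-O(1/n)$ such that, for every set $\scP$ of odd primes and every $k\geq k_0$,
\[
\PP(\Omega,\text{ and }d_p\geq k\text{ for some }p\in\scP)\leq\min(\#\scP,n^6)\,2^{-k}.
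\]
\end{lemma}
\begin{proof}
By \eqref{eq:incl} and a union bound, there is $\beta>0$ such that, with probability $1-e^{-cn^2}$, any $\beta n^2$ edges lie in fewer than $\delta_0n^2/2$ triangles of $T$. Put $\eta=\beta\delta_0/18$. Let $\Omega$ be the intersection of this event with the events of Lemma \ref{lem:core}, Proposition \ref{prop:sparse}, and Proposition \ref{prop:zeros} for $\eta$ and $\delta_1$. Put $k_0=M+1$.

Assume $\Omega$ and $d_p\geq k$. Let $Y$ be the set of triangles spanned by $T$ over $\F_p$. We claim that $\#Y<\eta n^3$. Otherwise some vertex lies in $3\eta n^2$ triangles of $Y$, so the map $\Gamma\to H(T)\otimes\F_p$ has a representative with that many zeros. A nonzero functional that kills the $M$ values of Proposition \ref{prop:zeros} would contradict Proposition \ref{prop:sparse}.

It follows that at most $\beta n^2$ edges lie in more than $\delta_0n/6$ triangles of $Y$. Remove all triangles on these edges from $Y$, and call the result $Y^\circ$. By Cauchy-Schwarz, $A_{Y^\circ}\leq(\delta_0/2)I$.

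Delete $k$ random triangles of $T$ one at a time. Before each deletion a nonzero $2$-cycle modulo $p$ remains. Its support contains at least $\delta_0n^2/2$ triangles of $Y^\circ$. So with probability at least $\delta_0^k$, all deleted triangles lie in $Y^\circ$ and $T_k$ still spans $Y$.

On the other hand, given $T_k$, Lemma \ref{lem:primes} leaves at most $\min(\#\scP,n^6)$ possibilities for its span, and hence for $Y^\circ$. For each, \eqref{eq:cond} bounds the probability of $T\smallsetminus T_k\subset Y^\circ$ by $(\delta_0/2)^k$. Comparing the two estimates proves the lemma.
\end{proof}

\subsection{Deleting a few triangles}

For $1\leq D\leq144\log^2n$ put
\[
Z=e^{\sqrt D},\qquad d=\lfloor\delta_0D/20\rfloor.
\]
Let $\scP_D$ be the set of odd primes up to $Z$ if $Z<n^6$, and the set of all odd primes otherwise. For a subspace $W\subset H(S)\otimes\F_p$, we write $W^\perp\subset\Hom(H(S),\F_p)$ for its annihilator.

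A \emph{walk of length $m$} is a sequence $(u_1,\dots,u_m)\in[n]^m$. It defines the element $\sum_j[u_j,u_{j+1}]$ of $\Gamma$, where indices are taken modulo $m$ and $[u,u]=0$. For a uniform walk $y$,
\begin{equation}
\label{eq:trace}
\E\,e(\psi(y))=\tr(X_\psi/n)^m.
\end{equation}

\begin{definition}
An independent set $S$ of $r-D$ triangles is \emph{$\theta$-good} if the following hold for all $p\in\scP_D$.
\begin{itemize}
\item[(i)] $H(S)$ has no $p$-torsion.
\item[(ii)] If $W\subset H(S)\otimes\F_p$ has dimension at most $d$, then the proportion of $\psi\in W^\perp$ with $a(\psi)\geq\theta$ is at most $2\exp(-\theta^8d/32)$.
\end{itemize}
\end{definition}

\begin{proposition}
\label{prop:good}
Fix $\theta>0$. If $D$ exceeds a constant depending on $\theta$, then $T_D$ is $\theta$-good with probability $1-O(e^{-cD})-O(n^{-1/2})$.
\end{proposition}
\begin{proof}
Add uniform triangles $\tau_1,\dots,\tau_{4d}$ to $T$. Outside an event of the stated size, they are new and distinct, Lemma \ref{lem:core} applies, and $d_p\leq d$ for all $p\in\scP_D$ by Lemma \ref{lem:rank}. The space of $2$-cycles then has dimension at most $5d$ over $\Q$ and over each of these $\F_p$.

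Deleting a random triangle of $T$ reduces a nonzero cycle space with probability at least $\delta_0$. So after $\lfloor D/2\rfloor$ deletions no rational cycle remains, except with probability $e^{-cD}$. By Lemma \ref{lem:primes}, cycles then remain for at most $Z$ primes of $\scP_D$. The other deletions remove all of them, except with probability $Ze^{-cD}$.

By Markov's inequality, $S=T_D$ has the following property with the stated probability. With conditional probability above $1/2$, the list $S\cup\{\tau_1,\dots,\tau_{4d}\}$ is independent over $\F_p$ for all $p\in\scP_D$. This gives (i). It also shows that no subspace of $H(S)\otimes\F_p$ of dimension at most $3d$ contains nine tenths of all triangles. Indeed, independence would require $d$ of the $\tau_i$ to lie outside it, and this has probability at most $0.4$.

Put $\eta=\theta^4/16$. We claim that a subspace $W'$ of dimension at most $2d$ contains at most a fraction $\eta$ of the walks of length $4$. Suppose not, and let $f$ represent the map from $\Gamma$ to $(H(S)\otimes\F_p)/W'$. Fixing two consecutive vertices of the walk, we find functions $g,g'$ with $f(i,j)=g(j)-g'(i)$ for $\eta n^2$ pairs $(i,j)$. Split the vertices randomly into two parts, and use $g$ on one part and $g'$ on the other. This gives a representative with at least $\eta n^2/5$ zeros. By Proposition \ref{prop:zeros}, a subspace of dimension at most $2d+M\leq3d$ contains nine tenths of all triangles. This contradiction proves the claim.

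To prove (ii), take independent uniform walks $y_1,\dots,y_d$ of length $4$. With probability at least $3/4$, at most $4\eta d$ of them lie in the span of $W$ and the earlier ones. If $a(\psi)\geq\theta$, then by \eqref{eq:trace}, with probability at least $3/4$,
\[
\sum_i\operatorname{Re}e(\psi(y_i))\geq\theta^4d/2.
\]
Now fix walks with the first property and take $\psi$ uniform in $W^\perp$. Its values on the walks that enlarge the span are independent and uniform. By Hoeffding's inequality, the displayed event has probability at most $\exp(-\theta^8d/32)$. Averaging gives (ii).
\end{proof}

\section{Closed walks}
\label{sec:walks}

In this section, we replace $D$ triangles by walks of length
\[
\ell=2\lfloor(\log n)/100\rfloor.
\]

\subsection{The enlarged list}

\begin{definition}
The \emph{walk model} is a random pair $(S,\mathbf c)$, where $S$ is a set of $r-D$ triangles and $\mathbf c=(c_1,\dots,c_D)$ is a sequence of walks of length $\ell$. Its probability is proportional to $m(S\cup\mathbf c;S^1\times S^1)$ if $H(S\cup\mathbf c)$ is finite, and is zero otherwise.
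\end{definition}

View $h\in\Gamma_\R$ as an antisymmetric matrix with zero row sums. For a uniform walk $y$ of length $\ell$, the terms $h(u_j,u_{j+1})$ are uncorrelated and have variance $2|h|^2/n^2$. Hence $\E\,h(y)^2=2\ell|h|^2/n^2$. For a set $\scC$ of walks, define a quadratic form on $\Gamma_\R$ by
\[
B_\scC(h)=\frac{n^2}{2\ell}\,\E\bigl[1_\scC(y)\,h(y)^2\bigr].
\]

\begin{lemma}
\label{lem:model}
In the walk model, the following hold.
\begin{itemize}
\item[(i)] $S$ has the law of $T_D$. The total weight is that of all hypertrees multiplied by $(2\ell n^{\ell-3})^D\,r(r-1)\cdots(r-D+1)$.
\item[(ii)] Given $S$ and the $c_i$ with $i\notin I$, the probability that $c_i\in\scC$ for all $i\in I$ is the determinant of $B_\scC$ on a subspace of dimension $\#I$.
\item[(iii)] The $D\ell$ vertices of $\mathbf c$ are distinct with probability $1-O(n^{-1/2})$.
\end{itemize}
\end{lemma}
\begin{proof}
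As quadratic forms on $\Gamma_\R$, the squares of all triangles sum to $n$ times the identity, and the squares of all walks sum to $2\ell n^{\ell-2}$ times the identity. So (i) and (ii) follow from Cauchy-Binet. The same formula shows that the law of any one or two of the walks is the uniform law biased by their Gram determinant. This determinant is at most $\ell^4$ and has mean at least $1$, which gives (iii).
\end{proof}

\subsection{Wheels}

A \emph{wheel} of $T$ is a sequence $(v;u_1,\dots,u_\ell;w)$ of distinct vertices such that the triangles of $T$ containing an edge $vu_j$ are exactly $vu_1w$ and the $\ell$ triangles $vu_ju_{j+1}$. We call $v$ the hub, $(u_j)$ the rim, $w$ the anchor, and the edges $vu_j$ the spokes.

\begin{theorem}
\label{thm:couple}
For $1\leq D\leq144\log^2n$, we can couple $T$ and the walk model so that the following hold with probability $1-O(n^{-c})$. The groups $H(T)$ and $H(S\cup\mathbf c)$ are isomorphic. Moreover, for every odd prime $p$, the group $\Hom(H(S\cup\mathbf c),\F_p)$ has no nonzero sparse element.
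\end{theorem}
\begin{proof}
\emph{Step 1: a bijection.}
Call $D$ wheels \emph{compatible} if all their hubs and rim vertices are distinct, and no anchor is among these vertices. Let $w_D(T)$ be the number of compatible sequences of $D$ wheels.

Given such a sequence, remove the triangles $vu_ju_{j+1}$ of each wheel. On each spoke $vu_j$ with $j\geq2$, add a triangle whose third vertex is not a hub or a rim vertex. Let $S$ be the resulting set and let $\mathbf c$ be the sequence of rims.

Eliminating the spokes shows that $H(T)$ and $H(S\cup\mathbf c)$ have the same presentation. Its generators are the cycles that avoid the spokes. Its relations are the rims and the triangles that contain no spoke. Corresponding homomorphisms have representatives that agree off the $D\ell$ spokes.

Conversely, given $(S,\mathbf c)$, call $(v_1,\dots,v_D)$ a \emph{hub sequence} if two conditions hold. First, these vertices and those of $\mathbf c$ are all distinct. Second, each edge from $v_i$ to $c_i$ lies in exactly one triangle of $S$, whose third vertex is none of these vertices. Let $h_D(S,\mathbf c)$ be the number of hub sequences.

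The construction is a weight-preserving bijection from hypertrees with compatible wheels and chosen third vertices to pairs $(S,\mathbf c)$ with a hub sequence. The third vertices can be chosen in $(n-D(\ell+1))^{(\ell-1)D}$ ways. So the law of $T$ biased by $w_D$ is coupled exactly with the walk model biased by $h_D$. We show that both biases are negligible.

\emph{Step 2: hubs.}
For a set $C$ of $\ell$ vertices, let $F(C)$ count the vertices $v\notin C$ such that each edge from $v$ to $C$ lies in exactly one triangle of $T$, whose third vertex is outside $C$. Put $\mu=\E F(C)$.

Fix $v$ and the $\ell$ third vertices. Let $U$ be the set of edges from $v$ to $C$. Let $Y$ consist of the $\ell$ chosen triangles and all triangles with no edge in $U$. If $T\subset Y$, then $T$ contains the chosen triangles. Taking a Schur complement in \eqref{eq:block} gives
\[
\PP(T\subset Y)\geq n^{-\ell}\det(I-B),\qquad
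B=\frac1n\sum_{\tau\text{ has an edge in }U}(\partial\tau)_{U'}(\partial\tau)_{U'}^{\mathsf T}.
\]
The matrix $B$ has trace at most $2\ell$ and norm at most $2\ell/n$. So the determinant is at least $e^{-3\ell}$. Summing over the choices gives $\mu\geq(n-\ell)e^{-4\ell}\geq n^{0.9}$.

The function $F(C)$ is $3$-Lipschitz and depends only on the triangles meeting $C$. Their expected number is at most $2\ell n$. By \eqref{eq:pp} and \eqref{eq:incl}, outside an event of probability $\exp(-n^{0.05})$, we have $|F(C)-\mu|\leq n^{0.7}$ for all $C$, and every edge lies in at most $n^{0.1}$ triangles.

By Lemma \ref{lem:model}(i), the same holds for $S$, up to an error $3D$ in $F(C)$. Suppose that the vertices of $\mathbf c$ are distinct, and choose the hubs one at a time. The distinctness conditions exclude at most $n^{0.2}$ candidates at each step. Thus $h_D=(\mu+O(n^{0.7}))^D$. Since always $h_D\leq n^D$, Lemma \ref{lem:model}(iii) gives
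\[
\E\,|h_D/\mu^D-1|=O(n^{-c}).
\]

\emph{Step 3: wheels.}
Put $\omega=2\ell r\mu/n^2\geq n^{0.9}$. Steps 1 and 2, with Lemma \ref{lem:model}(i), give $\E w_j=(1+O(n^{-c}))\omega^j$ for $j=1,2,D$.

The difference $w_1^2-w_2$ counts incompatible pairs of wheels, and such pairs share a vertex. By \eqref{eq:incl}, the expected number of those with no common triangle is at most
\[
(\ell+2)^2n^{2\ell+3}(3/n)^{2\ell+2}\leq n^{1.1}.
\]
A wheel is determined up to reversal by its hub and one spoke. So it shares a triangle with at most $12(\ell+1)$ wheels. Hence $\E(w_1^2-w_2)=O(n^{-c}\omega^2)$.

By Chebyshev's inequality, $w_1=(1+O(n^{-c}))\omega$ with probability $1-O(n^{-c})$. For $D\geq2$ we have $0\leq w_1^D-w_D\leq D^2w_1^{D-2}(w_1^2-w_2)$. So also $w_D=(1+O(n^{-c}))\omega^D$ with probability $1-O(n^{-c})$. Together with the value of $\E w_D$, this gives $\E\,|w_D/\omega^D-1|=O(n^{-c})$.

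Thus both biases change the laws by $O(n^{-c})$ in total variation. The assertion on sparse elements follows from Proposition \ref{prop:sparse}, because only $D\ell n$ triangles contain a spoke.
\end{proof}

\subsection{Long and short walks}

For a finite subgroup $V\subset\Hom(\Gamma,S^1)$, put
\[
\rho_m(V)=\frac1{\#V}\sum_{\psi\in V}a(\psi)^m,\qquad\rho(V)=\rho_{\ell/2-2}(V).
\]
By \eqref{eq:trace}, for even $m$, a uniform walk $y$ of length $m$ satisfies
\begin{equation}
\label{eq:short}
\rho_m(V)\leq\PP(V\text{ kills }y)\leq\rho_{m-2}(V).
\end{equation}
The rows and columns of $X_\psi$ have length $\sqrt n$, so for $j\geq2$,
\begin{equation}
\label{eq:arc}
|(X_\psi^j)_{uv}|/n^{j-1}\leq a(\psi)^{j-2}.
\end{equation}

\begin{lemma}
\label{lem:long}
If $\scC$ is the set of walks of length $\ell$ killed by $V$, then $B_\scC\leq2\rho(V)I$.
\end{lemma}
\begin{proof}
Split the walk into two arcs $y',y''$ of $\ell/2$ steps. Then $h(y)^2\leq2h(y')^2+2h(y'')^2$. Given one arc, Fourier inversion and \eqref{eq:arc} show that the walk is killed with probability at most $\rho(V)$. Finally, $\E\,h(y')^2+\E\,h(y'')^2=\E\,h(y)^2$.
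\end{proof}

Define
\[
|\psi|=\min\|X_\psi\pm gg^*\|_F/n,
\]
where the minimum is over both signs and all $g\in\mathbb C^n$ with entries of modulus one. Put $s_0=\sqrt{\delta_1}/6$.

\begin{lemma}
\label{lem:norm}
We have $|\psi+\psi'|\leq|\psi|+|\psi'|$ and
\[
2(1-a(\psi))\leq|\psi|^2\leq10(1-a(\psi)).
\]
If $\psi$ has odd order and all its multiples satisfy $|j\psi|\leq s_0$, then $\psi$ is sparse.
\end{lemma}
\begin{proof}
Subadditivity follows by multiplying entries. We have $|\psi|^2=2-2\max_g|g^*X_\psi g|/n^2$, and the maximum is at most $an^2$, where $a=a(\psi)$. Averaging over the columns $g$ of $X_\psi$ shows that it is at least $|\tr X_\psi^3|/n\geq(a^3-(1-a^2))n^2$. This gives both inequalities.

Under the last hypothesis, squaring the entries shows that $X_{2j\psi}$ is within $2s_0n$ of some $gg^*$. So the average of $\operatorname{Re}e(2jf(uvw))$ over all triples is at least $1-18s_0^2$. Averaging over $j$, we find that $\psi$ kills all but a fraction $\delta_1/2$ of the triples.
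\end{proof}

The next estimate follows the level set argument of \cite{kks, tv-det}.

\begin{proposition}
\label{prop:swap}
Let $p$ be odd, and let $V\subset\Hom(\Gamma,\F_p)$ be a subspace with no nonzero sparse element. Let $k\geq2$, and let $m$ be large in terms of $k$. Then
\[
\rho_{10k^2m}(V)\leq\frac1{\#V}+\frac2k\rho_m(V).
\]
\end{proposition}
\begin{proof}
Order the nonzero elements $\psi_1,\psi_2,\dots$ of $V$ so that $s_j=|\psi_j|$ increases, and put $a_j=a(\psi_j)$. By Lemma \ref{lem:norm}, $a_j\leq\exp(-s_j^2/10)$, and $a_j\geq\exp(-s_j^2)$ if $s_j\leq1$.

If $s_j>s_0/k$, then $a_j^{10k^2m}\leq a_j^m/k$ for large $m$.

Suppose that $s_j\leq s_0/k$, and put $\Sigma=\{0,\psi_1,\dots,\psi_j\}$. By Lemma \ref{lem:norm}, the $k$-fold sumset of $\Sigma$ contains no nonzero subgroup. So its stabilizer is trivial, as are those of the smaller sumsets. Kneser's theorem (\cite[Theorem 5.5]{tv-book}) says that $\#(\Sigma_1+\Sigma_2)\geq\#\Sigma_1+\#\Sigma_2-1$ when $\Sigma_1+\Sigma_2$ has trivial stabilizer. Hence the $k$-fold sumset has at least $kj+1$ elements, and $s_{kj}\leq ks_j$. Therefore
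\[
a_j^{10k^2m}\leq\exp(-ms_{kj}^2)\leq\frac1k\sum_{k(j-1)<i\leq kj}a_i^m.
\]
Summing over both ranges of $j$ proves the assertion.
\end{proof}

\section{The global Cohen-Lenstra law}
\label{sec:global}

In this section, we combine the preceding results.

\subsection{Large primes}

\begin{theorem}
\label{thm:large}
We have
\[
\lim_{t\to\infty}\limsup_{n\to\infty}\PP\bigl(d_p\geq2\text{ and }p^{d_p}\geq t\text{ for some odd prime }p\bigr)=0.
\]
\end{theorem}
\begin{proof}
Let $D$ run over the powers of $4$, up to the first one with $Z\geq n^6$. Then $Z\leq n^{12}$ throughout. Let $\mathcal E_D$ be the event that some $p\in\scP_D$ has $d_p\geq2$ and $p^{d_p}\geq Z$. We show that, for $D$ above a constant,
\begin{equation}
\label{eq:ED}
\PP(\mathcal E_D)\leq CDZ^{-1/2}+Ce^{-cD}+O(n^{-c}).
\end{equation}
This suffices. Multiplying $D$ by $4$ squares $Z$, so the event in the theorem is covered by the $\mathcal E_D$ with $Z^2\geq t$. There are only $O(\log\log n)$ values of $D$.

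Choose a constant $k$ so large that $2(2e)^D(8/k)^d\leq e^{-D}$ for all large $D$. Let $m$ be the largest even integer with $10k^2m\leq\ell/2-2$. Choose a constant $\theta>0$ with $\theta^{m-2}\leq n^{-49}$. We call walks of length $m$ short.

By Theorem \ref{thm:couple} we may work in the walk model. By Proposition \ref{prop:good} and Lemma \ref{lem:model}(i), we may fix a $\theta$-good $S$. For $p\in\scP_D$, the space $\Lambda_p=H(S)\otimes\F_p$ has dimension $D$. Let $W_p\subset\Lambda_p$ be the span of $\mathbf c$. We may assume that no $W_p^\perp$ has a nonzero sparse element.

\emph{Step 1: $W_p$ is rarely concentrated.}
Let $\scW$ be the set of pairs $(p,W)$ such that $p\in\scP_D$, $W\subsetneq\Lambda_p$, the space $W^\perp$ has no nonzero sparse element, and
\[
\rho(W^\perp)>2/\#W^\perp+Z^{-3}.
\]
We claim that, given $S$, the probability that $(p,W_p)\in\scW$ for some $p$ is at most $e^{-D}$.

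Fix $(p,W)\in\scW$, and let $\sigma(W)$ be the probability that a uniform short walk lies in $W$. By \eqref{eq:short} and Proposition \ref{prop:swap},
\[
\sigma(W)\geq(k/4)\rho(W^\perp)\geq Z^{-3}.
\]
By \eqref{eq:short} and goodness, a short walk lies in a given subspace of dimension at most $d$ with probability at most $\theta^{m-2}+2\exp(-\theta^8d/32)\leq Z^{-4}$.

Let $\mathbf y=(y_1,\dots,y_d)$ be independent uniform short walks. They lie in $W$ and are linearly independent there with probability at least
\[
(\sigma(W)-Z^{-4})^d\geq\sigma(W)^d/2.
\]
If this happens and $W_p=W$, then by the exchange lemma there is a $d$-subset $I\subset[D]$ such that $W$ is spanned by $\mathbf y$ and $\mathbf c_{I^c}=(c_i)_{i\notin I}$. Thus the probability in the claim is at most
\[
2\sum_I\E\sum_{(p,W)\in\scW}\sigma(W)^{-d}\;
1[\mathbf y,\mathbf c_{I^c}\text{ span }W]\;\PP(\mathbf c_I\subset W\mid S,\mathbf c_{I^c}).
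\]
By Lemmas \ref{lem:model}(ii) and \ref{lem:long}, the last factor is at most $(2\rho(W^\perp))^d$. So each term of the inner sum is at most $(8/k)^d$.

Given $\mathbf y$ and $\mathbf c_{I^c}$, each prime contributes at most one term. We check that at most $e^D$ primes contribute. This is clear if $Z<n^6$. Otherwise apply Lemma \ref{lem:primes} to $S\cup\mathbf y\cup\mathbf c_{I^c}$ and the list of all walks of length $\ell$. There are at most $(n^\ell+1)n^3\leq e^D$ exceptional primes. For any other prime, $\mathbf c_I\subset W$ would put $S\cup\mathbf c$ in a proper rational subspace, and such pairs have probability zero.

The total is therefore at most $2\cdot2^De^D(8/k)^d\leq e^{-D}$, as claimed.

\emph{Step 2: one redundant walk.}
Suppose that $\mathcal E_D$ holds with the prime $p$, and that $(p,W_p)\notin\scW$. Then
\begin{equation}
\label{eq:small}
\rho(W_p^\perp)\leq2/\max(Z,p^2)+Z^{-3}.
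\end{equation}
Since $W_p\neq\Lambda_p$, some $c_i$ can be omitted without changing $W_p$.

Fix $i$ and condition on the other walks. They determine a subspace $W\subset\Lambda_p$ for each $p$. We need only those primes for which $W$ has codimension at least two and satisfies \eqref{eq:small}. The rational corank is one, so these primes divide the $S^1$-multiplicity of the list formed by $S$ and the other walks. By Lemma \ref{lem:primes} and the definition of $\scP_D$, there are at most $Z$ of them.

For each one, Lemmas \ref{lem:model}(ii) and \ref{lem:long} bound the probability of $c_i\in W$ by $2\rho(W^\perp)$. Summing over $p$ and $i$ gives at most
\[
D\Bigl(\sum_p\frac4{\max(Z,p^2)}+2Z^{-2}\Bigr)\leq CDZ^{-1/2}.
\]
This proves \eqref{eq:ED}.
\end{proof}

\subsection{Small primes}

For a single prime, the next statement is the theorem of \cite{local}. We need the joint law, and the walk model gives a short proof.

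\begin{proposition}
\label{prop:local}
For a finite set of odd primes $p$, the $p$-parts of $H(T)$ converge jointly in law to the $Y_p$.
\end{proposition}
\begin{proof}
Let $G$ be an abelian group of odd order $q$. Fix $D$ with $Z\geq q$, and take the walk model with a $(1/2)$-good $S$. Then $\#\Hom(H(S),G)=q^D$.

Call $\Psi\in\Hom(H(S),G)$ \emph{spread} if $\chi\Psi$ is not sparse for any character $\chi$ of $G$ of prime order. A sparse $\psi$ has $a(\psi)\geq\tr(X_\psi/n)^3\geq1/2$. So by goodness, the proportion of spread $\Psi$ is $1-O(qe^{-cD})$.

Let $\Psi$ be spread and let $\chi$ be any nontrivial character. Lemma \ref{lem:norm} gives $|\chi\Psi|>s_0/q$, so $a(\chi\Psi)\leq1-s_0^2/(10q^2)$. Expand $h(y)^2$ into $\ell^2$ products of two steps. In each product, an arc of at least $\ell/2-1$ steps is not involved. Hence by \eqref{eq:arc},
\[
\bigl|\E[e(\chi\Psi(y))h(y)^2]\bigr|\leq\ell\,a(\chi\Psi)^{\ell/2-3}\,\E\,h(y)^2=o(1)\,\E\,h(y)^2.
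\]
So the set $\scC$ of walks killed by $\Psi$ satisfies $\|B_\scC-I/q\|=o(1)$. By Lemma \ref{lem:model}(ii), $\Psi$ kills $\mathbf c$ with probability $(1+o(1))q^{-D}$.

Spread homomorphisms are surjective. Conversely, by Theorem \ref{thm:couple}, with probability $1-o(1)$ every surjection from $H(S\cup\mathbf c)$ to $G$ is spread. There are never more than $q^D$ of them when $S$ is good. Therefore
\[
\E\bigl[1_{S\text{ good}}\,\#\Sur(H(S\cup\mathbf c),G)\bigr]=1+O(qe^{-cD})+o(1).
\]

Now let $D$ tend to infinity sufficiently slowly with $n$. Put $H_n=H(S\cup\mathbf c)$ if $S$ is good, and $H_n=0$ otherwise. Then $\E\,\#\Sur(H_n,G)\to1$ for every $G$ of odd order. Also $H_n\simeq H(T)$ with probability $1-o(1)$. Apply Theorem \ref{thm:wood}, with $b$ a high power of the product of the given primes.
\end{proof}

\subsection{The limit law}

For a finite abelian group $B$, let $B^\flat$ be obtained by deleting its largest invariant factor. Thus $B^\flat=0$ exactly when $B$ is cyclic, and $B^\flat$ is the direct sum of the groups $(B_p)^\flat$. Since $1-\pi_p(0)-\pi_p(1)=O(p^{-4})$, the group $\bigoplus_pY_p^\flat$ is almost surely finite.

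\begin{theorem}
\label{thm:main}
Let $T$ be the $2$-dimensional determinantal hypertree on $n$ vertices. For every finite abelian group $B$,
\[
\lim_{n\to\infty}\PP\bigl((H_1(T;\Z)_{\odd})^\flat\simeq B\bigr)
=\PP\Bigl(\bigoplus_{p\text{ odd}}Y_p^\flat\simeq B\Bigr).
\]
\end{theorem}
\begin{proof}
By Proposition \ref{prop:local}, the assertion holds if both sides are restricted to the primes up to $t$. By Theorem \ref{thm:large}, the larger primes change the group on the left with a probability whose upper limit tends to zero as $t\to\infty$. The same is true on the right.
\end{proof}

\begin{corollary}
For each $g\geq1$, the probability that $H_1(T;\Z)_{\odd}$ can be generated by $g$ elements tends to
\[
\prod_{p\text{ odd}}\;\sum_{j=0}^g\pi_p(j).
\]
Both the number of generators of this group and the ratio of its order to its exponent are bounded in probability.
\end{corollary}

\begin{example}
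For $g=1$, the factors at $p=3,5,7$ are $0.9802\ldots$, $0.9979\ldots$ and $0.9995\ldots$. The full product is $0.9775\ldots$, the constant stated in the introduction.
\end{example}

\begin{remark}
Our results say nothing about the $2$-part. Proposition \ref{prop:sparse} fails for $p=2$, because $5$-cycles support cocycles modulo $2$ with probability bounded away from zero (\cite{mes-two}).
\end{remark}

\end{document}
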